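\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Sing}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\step}[1]{\par\smallskip\noindent{\sc Step #1.}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}
\newtheorem*{hypw}{Hypothesis $1'$}
\numberwithin{equation}{section}

\begin{document}
\title[Viscous limits of Riemann problems with large data]{Uniform variation bounds for self-similar viscous limits of Riemann and boundary Riemann problems with arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the self-similar viscous approximation
$$\partial_t U^\e+\partial_x F(U^\e)=\e\,t\,\partial_x\big(B(U^\e)\partial_x U^\e\big)$$
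of Riemann and boundary Riemann problems with data of arbitrary size. For every strictly hyperbolic $n\times n$ system with a convex entropy, and every dissipative viscosity matrix, we prove that the variation of the approximations inside any compact set of states is bounded uniformly in $\e$. In particular, a bound on the amplitude implies a bound on the total variation. No condition is placed on the growth of the flux or on the nonlinearity of the characteristic fields, and the boundary may be characteristic. We deduce convergence along subsequences. Wherever the approximations stay bounded, the jumps of the limit are chains of viscous profiles and its trace is joined to the boundary datum by a boundary layer. As an application, we solve the inflow boundary Riemann problem of gas dynamics and of magnetohydrodynamics, with the physical viscosity and arbitrary data.
\end{abstract}
\maketitle

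\section{Introduction and main results}
This paper deals with systems of conservation laws in one space variable,
\begin{equation}\label{cl}
\partial_t U+\partial_x F(U)=0,
\end{equation}
where $U$ ranges in an open convex set $\U\subseteq\R^n$ and $F$ is smooth. The book by Dafermos~\cite{D} is a general reference. Let $U^-,U^+\in\U$. In the \emph{Riemann problem} one prescribes $U(0,x)=U^\pm$ for $\pm x>0$. In the \emph{boundary Riemann problem} one works in the region $x>\sigma_0t$, where $\sigma_0\le0$ is given (usually $\sigma_0=0$); then $U^+$ is the Cauchy datum and $U^-$ is the Dirichlet datum. We treat both problems together by setting $\sigma_0=-\infty$ for the first.

When $|U^+-U^-|$ is small, the Riemann problem was solved by Lax~\cite{Lax} and Liu~\cite{Liu}. In the presence of a boundary, Gisclon and Serre~\cite{GS} observed that the limit of
\begin{equation}\label{classical}
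\partial_t U^\e+\partial_x F(U^\e)=\e\,\partial_x\big(B(U^\e)\partial_x U^\e\big)
\end{equation}
depends on the matrix $B$, through the boundary layers. The corresponding solution was constructed by Bianchini and Spinolo~\cite{BS1,BS2}; see also Ancona, Marson and Spinolo~\cite{AMS}. Christoforou and Spinolo~\cite{CS1} characterized it by a short list of properties, chiefly self-similarity, small total variation, admissibility of the jumps, and the existence of a boundary layer. They concluded that \eqref{classical} and the self-similar approximation
\begin{equation}\label{selfsim}
\partial_t U^\e+\partial_x F(U^\e)=\e\,t\,\partial_x\big(B(U^\e)\partial_x U^\e\big)
\end{equation}
have the same limit, provided both limits exist and have these properties; see also~\cite{CS2}. All these results concern small data.

For large data, the first question is whether a solution compatible with a given viscosity exists at all. This question goes back to Gel'fand~\cite{Gel}. Dafermos~\cite{D73,D74} proposed to reach large data through \eqref{selfsim}, which had also been considered by Kala\v snikov~\cite{Kal} and Tup\v ciev~\cite{Tup}. Its solutions $U^\e(t,x)=V(x/t)$ satisfy
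\begin{equation}\label{bvp}
\begin{cases}
\e\big(B(V)V'\big)'=\big(DF(V)-\xi\big)V' & \text{on } I:=\{\xi\in\R:\ \xi\ge\sigma_0\},\\
V(\sigma_0)=U^-,\qquad V(+\infty)=U^+.
\end{cases}
\end{equation}
The main obstacle in this program is to bound the total variation of $V$ uniformly in $\e$. For large data such bounds have been obtained for special systems, mostly of two equations: see~\cite{D73}, Dafermos and DiPerna~\cite{DD}, Slemrod and Tzavaras~\cite{ST}, Tzavaras~\cite{Tz95}, Joseph and LeFloch~\cite{JL3}, and the recent work of LeFloch and Pascual-de-Zulueta~\cite{LP}. For general systems they were proved for small data by Tzavaras~\cite{Tz96} and by Joseph and LeFloch~\cite{JL1,JL2}, with $B$ equal or close to the identity. By a different method, Sever~\cite{Sev} solved the Riemann problem in the large for systems with a convex entropy, under a strong form of genuine nonlinearity.

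Our main result is a variation bound for general systems, general viscosity matrices and arbitrary data. The hypotheses are listed in Section~\ref{s:hyp}. When $\U=\R^n$, Hypotheses 1--3 are exactly those of~\cite{CS1}.

\begin{thm}\label{t:bv}
Assume Hypotheses 1--3. For every $U^-,U^+\in\U$ and every compact set $K\subset\U$ there is a constant $C$ such that every solution of \eqref{bvp}, with any $\e\in\,]0,1]$, satisfies
\begin{equation}\label{main}
\int_{\{\xi\in I:\ V(\xi)\in K\}}|V'(\xi)|\,d\xi\le C .
\end{equation}
Without Hypothesis 1, the same holds for every compact $K$ on which $DF$ has simple eigenvalues.
\end{thm}

To describe the limit we use the equation of viscous profiles with speed $\sigma$,
\begin{equation}\label{prof}
B(W)\dot W=F(W)-\sigma W-m,\qquad m\in\R^n .
\end{equation}
Let $U_l,U_r$ be two equilibria of \eqref{prof}, so that they satisfy the Rankine--Hugoniot conditions. A \emph{chain of profiles} from $U_l$ to $U_r$ is a continuous curve $\Gamma$ in $\U$ from $U_l$ to $U_r$ with the following property: on each compact interval on which it meets no equilibrium, $\Gamma(s)=W(y(s))$ with $W$ a solution of \eqref{prof} and $y$ continuous and nondecreasing. Thus $\Gamma$ consists of equilibria and of heteroclinic orbits run forward. This notion takes the place, for large jumps, of the Liu condition used in~\cite{CS1}; compare Majda and Pego~\cite{MP}.

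\begin{thm}\label{t:lim}
Assume Hypotheses 2--4 and either Hypothesis 1 or its weaker form $1'$. Let $U^-,U^+\in\U$ be arbitrary. Then \eqref{bvp} has a solution for every $\e\in\,]0,1]$. Every sequence of solutions with $\e_j\to0$ has a subsequence $V_j$ for which there are a compact set $\Sing\subset I$ of measure zero, a function $V:I\setminus\Sing\to\U$ and a finite $\R^n$-valued measure $\mu$ supported in $\Sing$ such that the following hold.
\begin{enumerate}
\item A point lies outside $\Sing$ exactly when the $V_j$ stay in one compact subset of $\U$ near it. Outside $\Sing$, $V_j\to V$ except at countably many points, and $V$ has one-sided limits in $\U$. Also, $V(\xi)=U^\pm$ for $\xi\in I$ with $\pm\xi$ large.
\item The functions $V$, $F(V)$, $\eta(V)$, $q(V)$ are locally integrable. For every $Z\in\U$, in the sense of distributions in the interior of $I$,
$$\big(F(V)-\xi V\big)'+V=-\mu,\qquad \big(q(V|Z)-\xi\,\eta(V|Z)\big)'+\eta(V|Z)\le0,$$
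where $\eta(\cdot|Z)$, $q(\cdot|Z)$ is the relative entropy pair \eqref{rel}.
\item For every $\sigma>\sigma_0$ outside $\Sing$, there is a chain of profiles with speed $\sigma$ from $V(\sigma-)$ to $V(\sigma+)$.
\item Let $\sigma_0$ be finite and outside $\Sing$, and set $\bar U=V(\sigma_0+)$. Then \eqref{prof}, with $\sigma=\sigma_0$ and $m=F(\bar U)-\sigma_0\bar U$, has a solution with $W(0)=U^-$ which tends to an equilibrium $\underline U$ as $y\to+\infty$. There is a chain of profiles from $\underline U$ to $\bar U$.
\item The set $\Sing$ contains no speed that is tame in the sense of \eqref{tame}. If all speeds are tame, then all solutions of \eqref{bvp} with $0<\e\le1$ take values in one compact set, $\mu=0$, and $V(x/t)$ is a bounded entropy solution of \eqref{cl}. Under Hypothesis 1, their total variation is then bounded uniformly in $\e$.
\end{enumerate}
\end{thm}

We add three comments. First, \eqref{main} is local in the state space because large data may create a vacuum or a singular shock~\cite{KK}. The set $\Sing$ and the measure $\mu$ account for such phenomena. Second, Hypothesis~4 is only a normalization. It can always be met by multiplying $B$ by a positive scalar function, since every Riemannian metric is conformal to a complete one~\cite{NO}, and this does not change the orbits of \eqref{prof}. Third, we make no claim about uniqueness of the limit, which should not be expected for large data~\cite{Sev2}, or about the convergence of \eqref{classical}.

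The method also applies to singular viscosity matrices. Consider planar magnetohydrodynamics in Lagrangian coordinates:
\begin{equation}\label{mhd}
\begin{cases}
\tau_t-u_x=0,\\
u_t+\Pi_x=\e\,(\nu_1u_x/\tau)_x,\\
w_t-b_0b_x=\e\,(\nu_2w_x/\tau)_x,\\
\beta_t-b_0w_x=\e\,(\nu_3b_x/\tau)_x,\\
E_t+(\Pi u-b_0\,b\cdot w)_x=\e\big((\nu_1uu_x+\nu_2w\cdot w_x+\nu_3b\cdot b_x+\nu_4e_x)/\tau\big)_x .
\end{cases}
\end{equation}
Here $\tau$ is the specific volume, $e$ is the internal energy, $(u,w)\in\R\times\R^2$ is the velocity and $(b_0,b)\in\R\times\R^2$ is the magnetic field, with $b_0\ne0$ constant. Moreover,
$$\beta=\tau b,\quad p=(\gamma-1)e/\tau,\quad \Pi=p+\tfrac12|b|^2,\quad E=e+\tfrac12\big(u^2+|w|^2+\tau|b|^2\big).$$
The state is $U=(\tau,u,w,\beta,E)$ and $\U=\{\tau>0,\ e>0\}$. A boundary $x=\sigma_0t$ with $\sigma_0<0$ is an inflow boundary with mass flux $-\sigma_0$. We denote by $[\,\cdot\,]$ the right trace minus the left trace at $\xi=0$, and by $\boldsymbol\delta_0$ the Dirac mass at $0$.

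\begin{thm}\label{t:mhd}
Let $\gamma>1$, let $\nu_1,\dots,\nu_4$ be smooth positive functions of $(\tau,e)$, let $\sigma_0\in[-\infty,0[$, and let $U^-,U^+\in\U$ be arbitrary. There is a function $V:I\setminus\{0\}\to\U$ which has one-sided limits in $\U$ at every $\xi\neq0$, equals $U^\pm$ for $\xi\in I$ with $\pm\xi$ large, and satisfies (2)--(4) of Theorem~\ref{t:lim} with $\Sing=\{0\}$ and with the viscosity matrix of \eqref{mhd}. At $\xi=0$ the functions $u,w,b,p$ have one-sided traces in the sense of $L^1$ averages, and
$$[p]=0,\quad [b]=0,\quad [u]\ge0,\quad p\,[u]=0,\quad b_0[w]=b\,[u],\quad \mu=[u]\big(1,0,0,b,\tfrac12|b|^2\big)\boldsymbol\delta_0 .$$
So the line $x=0$ carries a contact discontinuity or a vacuum. The same holds for gas dynamics, where $w,b,\beta$ are omitted, and in that case $V$ has bounded variation away from $\xi=0$.
\end{thm}

For small data, the boundary Riemann problem for these systems is treated in~\cite{BS1,BS2}. For the wave patterns of the Riemann problem in magnetohydrodynamics, see Gogosov~\cite{Gog} and the numerical study~\cite{TY}.

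The proof of Theorem~\ref{t:bv} has three parts. The total entropy dissipation is bounded by the data alone. Each visit of $V$ to a small ball has bounded length. The number of visits is bounded. The last part is the main new point. It does not follow from the first, because $V$ can move along curves of contact discontinuities with almost no dissipation. We show that such a motion cannot cross the same small ball twice.

Section~\ref{s:pre} contains the a priori estimates. Theorems~\ref{t:bv}, \ref{t:lim} and~\ref{t:mhd} are proved in Sections~\ref{s:bv}, \ref{s:lim} and~\ref{s:mhd}.

\subsection{Hypotheses}\label{s:hyp}
\begin{hyp}
For every $U\in\U$, the matrix $DF(U)$ has $n$ distinct real eigenvalues.
\end{hyp}
\begin{hyp}
There are smooth functions $\eta,q:\U\to\R$ with $\nabla\eta\,DF=\nabla q$ and $D^2\eta$ positive definite. If $\U\ne\R^n$, then $\eta(U)\to+\infty$ as $U$ tends to any point of $\partial\U$.
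\end{hyp}
\begin{hyp}
The matrix $B$ is smooth, and $\|\zeta\|_U^2:=D^2\eta(U)\zeta\cdot B(U)\zeta>0$ for all $U\in\U$ and $\zeta\ne0$.
\end{hyp}
The remaining conditions play no role in Theorem~\ref{t:bv}.
\begin{hyp}
The Riemannian metric $\|\cdot\|_U$ on $\U$ is complete.
\end{hyp}
\begin{hypw}
For every $\xi\in\R$ and $m\in\R^n$, the set of $U\in\U$ such that $F(U)-\xi U=m$ and $\dim\ker(DF(U)-\xi)\ge2$ is totally disconnected.
\end{hypw}
We call a speed $\sigma$ \emph{tame} if for every $A>0$ there are $c>0$ and a compact $K\subset\U$ such that
\begin{equation}\label{tame}
\big\|B(U)^{-1}\big(F(U)-\xi U-m\big)\big\|_U\ge c\qquad\text{for } U\notin K,\ |\xi-\sigma|\le c,\ |m|\le A .
\end{equation}
For example, suppose that $\U=\R^n$, $B$ is bounded, $\|\zeta\|_U\ge c|\zeta|$, and $|F(U)-\xi U|\to\infty$ as $|U|\to\infty$, locally uniformly in $\xi$. Then Hypothesis~4 holds and all speeds are tame.

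\section{Preliminary results}\label{s:pre}
Hypothesis 2 is assumed throughout. It implies that $D^2\eta\,DF$ is symmetric. Unless we say otherwise, the positive constants $c$ and $C$ do not depend on $\e$, on the parameter $\delta$ introduced below, or on the particular solution.

\subsection{The relative entropy}
For $U,Z\in\U$ set
\begin{equation}\label{rel}
\begin{split}
\eta(U|Z)&=\eta(U)-\eta(Z)-\nabla\eta(Z)\cdot(U-Z),\\
q(U|Z)&=q(U)-q(Z)-\nabla\eta(Z)\cdot\big(F(U)-F(Z)\big).
\end{split}
\end{equation}
Both are $O(|U-Z|^2)$ on compact sets. Let $Z$ range in a compact set. Then $\eta(U|Z)\ge c|U-Z|^2$ for $U$ near $Z$, and by convexity $\eta(U|Z)\ge c|U-Z|$ elsewhere. Hence
\begin{equation}\label{coerc}
\eta(U|Z)\ge c\,\frac{|U-Z|^2}{1+|U|}\qquad\text{for all } U\in\U .
\end{equation}
By \eqref{coerc} and Hypothesis 2, for each $A$ the sets $\{\eta(\cdot|Z)\le A\}$ lie in one compact subset of $\U$.

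\subsection{Wave fans}\label{s:fans}
In terms of the viscous flux $P=\e B(V)V'$, the equation in \eqref{bvp} reads
\begin{equation}\label{sys}
\e V'=R(\xi,V)P,\qquad P'=\big(DF(V)-\xi\big)V',
\end{equation}
with $R=B^{-1}$. In order to cover \eqref{mhd} as well, we only assume the following.

\smallskip\noindent{\bf (A)} We are given a subspace $\PP\subseteq\R^n$, a set $\Sigma$ equal to $\emptyset$ or to $\{0\}$, and linear maps $R(\xi,U):\PP\to\R^n$ which are smooth in $(\xi,U)\in(\R\setminus\Sigma)\times\U$. The map $N(\xi,U):=(DF(U)-\xi)R(\xi,U)$ sends $\PP$ into itself. For $U$ in a compact set and $\xi$ bounded away from $\Sigma$,
$$|R(\xi,U)|\le C,\qquad D^2\eta(U)R(\xi,U)\pi\cdot\pi\ge c|\pi|^2\quad\text{for all }\pi\in\PP .$$

Under Hypothesis 3, (A) holds with $\PP=\R^n$, $\Sigma=\emptyset$ and $R=B^{-1}$. This is the only case needed for Theorems~\ref{t:bv} and~\ref{t:lim}. To a pair $(V,P)$ we associate
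\begin{gather*}
M=F(V)-\xi V-P,\qquad g=q(V)-\xi\eta(V)-\nabla\eta(V)\cdot P,\qquad \D=D^2\eta(V)V'\cdot P,\\
g_Z=q(V|Z)-\xi\eta(V|Z)-\big(\nabla\eta(V)-\nabla\eta(Z)\big)\cdot P .
\end{gather*}
Note that $g_Z-g+\nabla\eta(Z)\cdot M$ is an affine function of $\xi$ which depends only on $Z$.

Let $\e\in\,]0,1]$. If $\Sigma=\emptyset$ let $\delta=0$, and otherwise let $0<\delta<\min\{1,|\sigma_0|\}$. A \emph{fan} with data $U^\pm$ is a map $(V,P):I\to\U\times\PP$ which solves \eqref{sys} for $|\xi|\ge\delta$ and satisfies $V(\sigma_0)=U^-$, $V(+\infty)=U^+$. If $\delta>0$, we also require that $(V,P)$ be constant on each of $[-\delta,0[$ and $]0,\delta]$, and that $M$ and $g$ be continuous at $0$. Differentiating, we see that every fan satisfies $\D\ge0$ and, on the whole of $I$,
\begin{equation}\label{id}
M'=-V,\qquad g'=-\eta(V)-\D,\qquad g_Z'=-\eta(V|Z)-\D .
\end{equation}
By (A), where $V$ is in a compact set and $\xi$ is away from $\Sigma$,
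\begin{equation}\label{diss}
|P|\,|V'|\le C\D,\qquad\text{and}\qquad |P|^2\le C\e\D\ \text{ if } |\xi|\ge\delta .
\end{equation}
Suppose that $(\xi,V)$ stays in a compact subset of $(\R\setminus\Sigma)\times\U$ on an interval $J$, and that $\Lambda=\int_J|V'|>0$. Then $|(|P|^2)'|\le C\D$ on $J$ and $\Lambda\inf_J|P|\le C\int_J\D$. Therefore
\begin{equation}\label{smallP}
\sup_J|P|\le C\Big(\int_J\D\Big)^{1/2}+\frac C\Lambda\int_J\D .
\end{equation}

We also need a standard fact about $N$; compare~\cite{MP}.

\begin{lemma}\label{l:spec}
Let $\xi\notin\Sigma$ and $\dim\ker(DF(U)-\xi)\le1$. Then $N(\xi,U)$ has no eigenvalue on the imaginary axis, except possibly an algebraically simple eigenvalue $0$.
\end{lemma}
\begin{proof}
Let $H=D^2\eta(U)$ and $S=H(DF(U)-\xi)$, which is symmetric. If $N\pi=i\omega\pi$ with $\omega\in\R$ and $\pi\ne0$, then $z=R\pi$ satisfies $\bar z\cdot Sz=i\omega\,\bar z\cdot H\pi$. The left side is real, and $\mathrm{Re}(\bar z\cdot H\pi)>0$ by (A). Hence $\omega=0$. Since $R$ is injective, $\dim\ker N\le1$. Finally, if $N\pi_1=\pi_0$ and $N\pi_0=0$, then $HR\pi_0\cdot\pi_0=R\pi_0\cdot SR\pi_1=SR\pi_0\cdot R\pi_1=0$, so $\pi_0=0$.
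\end{proof}

\subsection{A priori estimates}
Entropy identities for \eqref{bvp} are classical; see~\cite{D,Tz96}. The point of the next lemma is that it needs neither a bound on $V$ nor a growth condition.

\begin{lemma}\label{l:apriori}
Let the data $U^\pm$ range in a compact set. There is $L>1$, with $L>|\sigma_0|$ if $\sigma_0$ is finite, such that every fan satisfies, with $I_L=I\cap[-L,L]$,
\begin{gather}
\int_I\D+\int_{I_L}\big(|V|+|\eta(V)|\big)+\sup_{I_L}\big(|M|+|g|\big)\le C,\label{ap1}\\
|V-U^\pm|+|V'|+|P|\le Ce^{-c(|\xi|-L+1)/\e}\qquad\text{for }\xi\in I,\ \pm\xi\ge L .\label{ap2}
\end{gather}
For $|\xi|\ge L-1$, the values $V(\xi)$ lie in a fixed compact subset of $\U$.
\end{lemma}
\begin{proof}
We discuss the end $+\infty$. If $\sigma_0=-\infty$, the other end is symmetric.

\step{1} Let $H=D^2\eta(U^+)$. By (A) there is $r>0$ such that the ball $\{|U-U^+|\le r\}$ lies in a fixed compact subset of $\U$ and $HR\pi\cdot\pi\ge c|\pi|^2$ on it, for $\xi\ge1$. While $V$ is in this ball, every solution of $\e\pi'=N(\xi,V)\pi$ satisfies $\e(H\pi\cdot\pi)'\le(C-c\xi)|\pi|^2$. So there is $L_0\ge1$ such that
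\begin{equation}\label{decay}
|\pi(\xi_2)|\le C|\pi(\xi_1)|\,e^{-c(\xi_2-\xi_1)/\e}
\end{equation}
whenever $L_0\le\xi_1\le\xi_2$ and $|V-U^+|\le r$ on $[\xi_1,\xi_2]$. This applies to $\pi=P$. Hence, for each single fan, $P$ and $V-U^+$ decay exponentially, and \eqref{id} gives
\begin{equation}\label{gpos}
g_{U^+}(\xi)=\int_\xi^{+\infty}\big(\eta(V|U^+)+\D\big)\ge0 .
\end{equation}
Set $a=\eta(U^+|U^-)$ and $\mathcal E=\int_I\D$. We have $g_{U^-}(\sigma_0)=0$, and $g_{U^-}(\xi)=q(U^+|U^-)-a\xi+o(1)$ as $\xi\to+\infty$. Integrating \eqref{id} we obtain
\begin{equation}\label{balance}
\mathcal E+\int_{\sigma_0}^0\eta(V|U^-)+\int_0^{+\infty}\big(\eta(V|U^-)-a\big)=-q(U^+|U^-).
\end{equation}

\step{2} Let $K_0$ be a fixed compact set containing $\{\eta(\cdot|U^-)\le a\}$ and the ball of Step 1. Where $V\in K_0$, \eqref{gpos} gives $c\,\xi|V-U^+|^2\le C|V-U^+|^2+C|V-U^+||P|$. After increasing $L_0$, we get
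\begin{equation}\label{fast}
|V-U^+|\le C|P|/\xi\qquad\text{if }\xi\ge L_0\text{ and }V\in K_0 .
\end{equation}
The last integrand in \eqref{balance} is at least $-a$ everywhere, and it is positive where $V\notin K_0$. By convexity,
\begin{equation}\label{conv}
\eta(V|U^-)-a\ge\big(\nabla\eta(U^+)-\nabla\eta(U^-)\big)\cdot(V-U^+).
\end{equation}
By \eqref{fast} and \eqref{diss}, this is at least $-C\sqrt{\D}/\xi$ if $\xi\ge L_0$ and $V\in K_0$. The Cauchy--Schwarz inequality now gives $\mathcal E\le C+C\sqrt{\mathcal E}$, and so $\mathcal E\le C$.

\step{3} Suppose $|V(\xi_0)-U^+|\ge r$ with $\xi_0\ge L_0$. Then $V$ later crosses the shell $r/2\le|U-U^+|\le r$. There $|P|\ge c\,\xi_0$ by \eqref{fast}, so $\mathcal E\ge c\,\xi_0$ by \eqref{diss}. Hence $|V-U^+|\le r$ on $[L_1,+\infty[$ for a fixed $L_1\ge L_0$, which we take larger than $|\sigma_0|$ if $\sigma_0$ is finite. By \eqref{diss}, $|P|\le C$ at some point of $[L_1,L_1+1]$. Now \eqref{decay} gives \eqref{ap2} with $L=L_1+2$; the factor $1/\e$ in $V'$ is absorbed by decreasing $c$.

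By \eqref{balance} and \eqref{ap2}, $\int_{I_L}\eta(V|U^-)\le C$. By \eqref{coerc}, this bounds the integrals of $|V|$ and $|\eta(V)|$ over $I_L$. Finally, $M$ and $g$ are bounded at $\xi=L$, and hence on $I_L$ by \eqref{id}.
\end{proof}

\section{Proof of Theorem~\ref{t:bv}}\label{s:bv}
Consider the open set
$$\mathcal R=\big\{(\xi,U)\in(\R\setminus\Sigma)\times\U:\ \dim\ker(DF(U)-\xi)\le1\big\}.$$
We prove the following statement.

\begin{prop}\label{p:bv}
Assume (A) and fix the data. For every compact $\mathcal K\subset\mathcal R$ there is $C$ such that every fan satisfies $\int_{\{\xi\in I_L:\ (\xi,V(\xi))\in\mathcal K\}}|V'|\le C$.
\end{prop}

Fix $(\xi_*,U_*)\in\mathcal R$. Let $\kappa>0$ be small and set
$$\rho=\kappa^3,\qquad J_*=\{\xi\in I_L:\ |\xi-\xi_*|\le\rho,\ |\xi|\ge\delta\}.$$
For small $\kappa$, $J_*$ is an interval on which \eqref{sys} holds. Since $\e P'=NP$, either $P$ never vanishes on $J_*$, or $P\equiv0$ and $V$ is constant there. We may assume the former. In Sections~\ref{s:dec} and~\ref{s:ret} the constants $c,C$ depend on $(\xi_*,U_*)$ but not on $\kappa$.

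\subsection{A decomposition of the viscous flux}\label{s:dec}
Near $U_*$, a fan consists of a monotone arc and two exponential layers. This picture is familiar from the center manifold constructions in~\cite{BB}, \cite[Section 9.8]{D} and~\cite[Lemma 3.1]{CS1}. The form we need follows from the usual invariant cone argument.

\begin{lemma}\label{l:cone}
Let $\kappa$ be small, and let $|V-U_*|\le\rho$ on a compact interval $J\subseteq J_*$. There is a subinterval $J^0\subseteq J$, possibly empty, such that
\begin{equation}\label{ends}
\int_{J\setminus J^0}|V'|\le C\kappa^{-1}\sup_J|P| .
\end{equation}
If $J^0\neq\emptyset$, then $\ker(DF(U_*)-\xi_*)$ is spanned by a unit vector $r_*$, the function $s=r_*\cdot(V-U_*)$ is strictly monotone on $J^0$, and
\begin{equation}\label{middle}
\Big|\frac{dV}{ds}-r_*\Big|+\Big|\frac{dP}{ds}\Big|\le C\kappa\qquad\text{on }J^0 .
\end{equation}
\end{lemma}
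\begin{proof}
A dot denotes the derivative in $y=\xi/\e$. Then $\dot V=(R_*+O(\rho))P$ and $\dot P=(N_*+O(\rho))P$, where $R_*$ and $N_*$ are the values at $(\xi_*,U_*)$. By Lemma~\ref{l:spec} we can write $P=P^s+P^0+P^u$, along the stable space, the kernel and the unstable space of $N_*$. In this proof we use on $\PP$ a scalar product for which these spaces are orthogonal and the quadratic form of $N_*$ is negative definite on the first and positive definite on the third. Thus
\begin{gather*}
\frac d{dy}|P^s|^2\le-2c|P^s|^2+C\rho|P|^2,\qquad \frac d{dy}|P^u|^2\ge2c|P^u|^2-C\rho|P|^2,\\
\Big|\frac d{dy}|P^0|^2\Big|\le C\rho|P|^2 .
\end{gather*}
Let $J^s=\{\xi\in J:|P^s|\ge\kappa|P|\}$. On $J^s$ we have $\rho|P|^2\le\kappa|P^s|^2$. So, for small $\kappa$,
$$\frac d{dy}|P^s|^2\le-c|P^s|^2,\qquad \frac d{dy}\big(|P^s|^2-\kappa^2|P|^2\big)\le-c|P^s|^2<0\qquad\text{on }J^s .$$
The second inequality shows that $J^s$ is empty or an initial subinterval of $J$. The first gives
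$$\int_{J^s}|V'|\,d\xi\le C\kappa^{-1}\int_{J^s}|P^s|\,\frac{d\xi}\e\le C\kappa^{-1}\sup_J|P| .$$
Reversing $y$, we see that $J^u=\{\xi\in J:|P^u|\ge\kappa|P|\}$ is empty or a final subinterval, with the same bound. This proves \eqref{ends} for $J^0=J\setminus(J^s\cup J^u)$.

On $J^0$ we have $|P-P^0|\le2\kappa|P|$, so $P^0\neq0$. If $J^0\ne\emptyset$, then $\ker N_*$ is spanned by a vector $\pi_*$, which we scale so that $r_*=R_*\pi_*$ is a unit vector. It spans $\ker(DF(U_*)-\xi_*)$. Write $P^0=\omega\pi_*$. Then $\omega$ does not vanish on $J^0$, and $|\dot V-\omega r_*|+|\dot P|\le C\kappa|\omega|$ there. This gives the remaining claims.
\end{proof}

\subsection{A fan cannot return at small cost}\label{s:ret}
A \emph{visit} is a connected component of $\{\xi\in J_*:|V-U_*|\le\rho\}$ containing a point where $|V-U_*|\le\rho/4$. A visit is \emph{complete} if $|V-U_*|=\rho$ at both of its endpoints. At most two visits are not complete.

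\begin{lemma}\label{l:return}
If $\kappa$ is small enough, there is $\theta>0$, independent of the fan, with the following property. If an interval $J\subseteq J_*$ contains two distinct complete visits, then
$$\int_J\big(1+|V|+\D\big)\ge\theta .$$
\end{lemma}
\begin{proof}
Let $J_1$ and $J_2$ be the two visits, in increasing order, and suppose that the integral is less than $\theta$. We choose $\kappa$ first and $\theta$ afterwards. Nothing is assumed about where $V$ goes between the visits.

\step{1} We show that both visits cross the hyperplane $\{s=0\}$. The length of $V$ on $J_i$ is at least $\rho$. By \eqref{smallP}, if $\theta$ is small then
\begin{equation}\label{tiny}
|P|\le\kappa^2\rho\qquad\text{on }J_1\cup J_2 .
\end{equation}
By \eqref{ends}, the length of $V$ on $J_i\setminus J_i^0$ is at most $C\kappa\rho$. Hence $|V-U_*|\ge(1-C\kappa)\rho$ at the endpoints of $J_i^0$, and $|V-U_*|\le\rho/3$ at some point of $J_i^0$. At that point $|s|\le\rho/3$. By \eqref{middle}, $s$ changes by at least $3\rho/5$ between that point and each endpoint. Since $s$ is monotone, it takes on $J_i^0$ every value in $[-\rho/4,\rho/4]$. Let $\xi_i\in J_i^0$ be the point where $s=0$, and write $V_i=V(\xi_i)$, $P_i=P(\xi_i)$.

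\step{2} We bound the dissipation between $\xi_1$ and $\xi_2$ from below. By \eqref{middle}, $|P|\ge|P_i|/2$ on the part of $J_i^0$ where $|s|\le c|P_i|/\kappa$. By \eqref{tiny}, this range of $s$ is contained in $[-\rho/4,\rho/4]$. We use the half of it that follows $\xi_1$ in $J_1^0$ and the half that precedes $\xi_2$ in $J_2^0$. Since $\D\ge c|P||V'|$, we obtain
\begin{equation}\label{lower}
\int_{\xi_1}^{\xi_2}\D\ge\frac c\kappa\big(|P_1|^2+|P_2|^2\big).
\end{equation}

\step{3} We bound the same quantity from above. Let $d=V_2-V_1$. Integrating $M'=-V$ gives
$$F(V_2)-F(V_1)-\xi_2d=P_2-P_1-\int_{\xi_1}^{\xi_2}(V-V_1).$$
The left side equals $(DF(U_*)-\xi_*)d+O(\rho|d|)$. Since $r_*\cdot d=0$, its norm is at least $c|d|$. Moreover, by \eqref{coerc} and the Cauchy--Schwarz inequality,
$$\Big(\int_{\xi_1}^{\xi_2}|V-V_1|\Big)^2\le C\int_{\xi_1}^{\xi_2}(1+|V|)\int_{\xi_1}^{\xi_2}\eta(V|V_1)\le C\theta\int_{\xi_1}^{\xi_2}\eta(V|V_1).$$
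Now we use \eqref{id} with $Z=V_1$. Since $g_{V_1}(\xi_1)=0$,
\begin{align*}
\int_{\xi_1}^{\xi_2}\big(\eta(V|V_1)+\D\big)=-g_{V_1}(\xi_2)&\le C|d|^2+C|d||P_2|\\
&\le C\big(|P_1|^2+|P_2|^2\big)+C\theta\int_{\xi_1}^{\xi_2}\eta(V|V_1).
\end{align*}
For small $\theta$ the last term is absorbed, so $\int_{\xi_1}^{\xi_2}\D\le C(|P_1|^2+|P_2|^2)$. As $P_1\ne0$ and the constants do not depend on $\kappa$, this contradicts \eqref{lower} when $\kappa$ is small.
\end{proof}

\subsection{Conclusion of the proof}
Fix $\kappa$ and $\theta$ as in Lemma~\ref{l:return}. Group the complete visits in consecutive pairs. By Lemma~\ref{l:return} and \eqref{ap1}, the number of visits is at most $3+C/\theta$. On each visit, $P=F(V)-\xi V-M$ is bounded by \eqref{ap1}. By Lemma~\ref{l:cone}, the length of $V$ on each visit is then at most $C\rho+C/\kappa$. Hence the integral of $|V'|$ over
$$\{\xi\in I_L:\ |\xi-\xi_*|\le\rho,\ |V(\xi)-U_*|\le\rho/4\}$$
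is bounded uniformly. Covering $\mathcal K$ by finitely many such neighborhoods proves Proposition~\ref{p:bv}. Theorem~\ref{t:bv} follows by taking $\mathcal K=[-L,L]\times K$ and using \eqref{ap2} for $|\xi|\ge L$. \qed

\section{Proof of Theorem~\ref{t:lim}}\label{s:lim}
\subsection{Existence of fans}
As in~\cite{D73,Sev}, existence follows from a priori bounds and degree theory. In this subsection $\e$ and $\delta$ are fixed, and constants may depend on them. A fan is determined by
$$x=\big(V(-\delta),P(-\delta),V(\delta),P(\delta)\big)\in(\U\times\PP)^2 .$$
Let $X$ be a closed submanifold of $(\U\times\PP)^2$ which is diffeomorphic to an open subset of $\R^{2n}$, contains all points $(Z,0,Z,0)$, and consists of values $x$ that satisfy the matching conditions at $\xi=0$ in the definition of a fan. If $\delta=0$, then $X$ is the diagonal.

\begin{lemma}\label{l:exist}
Assume (A) and let $X$ be as above. Suppose that, when the data range in a compact set, all fans take values $V$ in one compact subset of $\U$. Then there is a fan for every $U^-,U^+\in\U$.
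\end{lemma}
\begin{proof}
Let $O$ be the set of $x\in X$ which generate a fan, and let $\Phi(x)=(U^-,U^+)$ be its data.

\step{1} Let $x\in O$. Choose $\xi_1\ge L_0$ so large that $|V(\xi_1)-U^+|+|P(\xi_1)|$ is very small. This remains true for the solutions generated by nearby points of $X$. By \eqref{decay}, their length after $\xi_1$ is at most $C|P(\xi_1)|$ while they are in the ball of radius $r$ about $U^+$. So they never leave it, and they converge. The same argument, or continuous dependence if $\sigma_0$ is finite, applies at the other end. Thus $O$ is open. Writing $P$ by means of the fundamental matrix of $\e\pi'=N\pi$, and using \eqref{decay} and dominated convergence, we obtain
\begin{equation}\label{T}
U^\pm=V(\pm\delta)+T^\pm(x)P(\pm\delta),
\end{equation}
where the linear maps $T^\pm(x)$ are continuous in $x\in O$. In particular $\Phi$ is continuous.

\step{2} The map $\Phi:O\to\U\times\U$ is proper. Indeed, let $\Phi(x_k)$ converge in $\U\times\U$. By assumption and Lemma~\ref{l:apriori}, the corresponding fans stay in a compact subset of $\U\times\PP$. So a subsequence of $x_k$ converges to some $x\in X$, and the fans converge locally uniformly to the solution generated by $x$. By \eqref{ap2}, $x\in O$.

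\step{3} Fix $Z\in\U$ and let $x_0=(Z,0,Z,0)$. By \eqref{balance}, $x_0$ is the only preimage of $(Z,Z)$. By \eqref{T}, $\Phi$ is differentiable at $x_0$. For $x$ near $x_0$ we have $\int_0^{+\infty}|V-U^+|\le C|P(\delta)|$, by \eqref{decay}. We also have $|P(\pm\delta)|^2\le C\mathcal E$, by \eqref{diss} and Gronwall's lemma. Then \eqref{balance} and \eqref{conv} give
$$|P(-\delta)|^2+|P(\delta)|^2\le C|U^+-U^-|\big(|U^+-U^-|+|P(\delta)|\big).$$
Hence $|P(\pm\delta)|\le C|U^+-U^-|$, and \eqref{T} gives $|x-x_0|\le C|\Phi(x)-\Phi(x_0)|$. So the differential of $\Phi$ at $x_0$ is invertible, and the Brouwer degree of $\Phi$ at $(Z,Z)$ is $\pm1$. The degree of a proper map is constant on the connected set $\U\times\U$. Therefore $\Phi$ is onto.
\end{proof}

\subsection{Passage to the limit}
We pass to the limit in suitably parameterized graphs, in the spirit of LeFloch and Tzavaras~\cite{LT}.

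\begin{prop}\label{p:lim}
Assume (A) and Hypothesis $1'$. Let $B$ be a matrix function with $BR\pi=\pi$ for $\pi\in\PP$. Let $(V_j,P_j)$ be fans with the same data and with $\e_j,\delta_j\to0$. Then a subsequence satisfies (1)--(4) of Theorem~\ref{t:lim}, except that $\Sing$ always contains $\Sigma$. Moreover, $V_j\,d\xi$ converges weakly to $V\,d\xi+\mu$ on $I_L$.
\end{prop}
\begin{proof}
Let $Y=(I_L\setminus\Sigma)\times\U$, and fix a metric on its one-point compactification $\widehat Y=Y\cup\{\infty\}$. The graphs $G_j(\xi)=(\xi,V_j(\xi))$, with $G_j=\infty$ on $\Sigma$, are continuous curves $I_L\to\widehat Y$.

\step{1} We claim that, for each $\alpha>0$, the number of non-overlapping intervals on which $G_j$ has diameter at least $\alpha$ is bounded uniformly in $j$.

Suppose not. An arc of diameter at least $\alpha$ contains a subarc of diameter at least $\alpha/4$ whose distance from $\infty$ is at least $\alpha/4$. All such subarcs lie in one compact subset of $Y$. Let $\mathcal K_k$ be compact sets whose interiors increase to $\mathcal R$, and let $C_k$ be the constants given by Proposition~\ref{p:bv}. The measures
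$$\Big(1+|V_j|+\D_j+\sum_{k\ge1}2^{-k}C_k^{-1}\mathbf 1_{\mathcal K_k}(\xi,V_j)\,|V_j'|\Big)d\xi$$
have uniformly bounded mass on $I_L$. So, along a subsequence, we can choose such subarcs $G_j(J_j)$ whose intervals $J_j$ have mass tending to zero.

Extracting again, we may assume that $J_j$ shrinks to a point $\sigma\notin\Sigma$, and that the sets $V_j(J_j)$ converge in the Hausdorff distance to a compact connected set $\mathcal C\subset\U$ of positive diameter. By \eqref{smallP}, $P_j\to0$ on $J_j$. By \eqref{id} and \eqref{ap1}, we may assume that $M_j$ tends to a constant $m$ there. Hence $F(U)-\sigma U=m$ on $\mathcal C$. If $(\sigma,U)\in\mathcal R$ for some $U\in\mathcal C$, the length of the subarcs inside some $\mathcal K_k$ would be bounded from below, which is false. So $\dim\ker(DF-\sigma)\ge2$ on $\mathcal C$. This contradicts Hypothesis~$1'$.

\step{2} By Step 1, for each $k\ge1$ we can divide $I_L$ into at most $n_k$ intervals on which $G_j$ has diameter at most $1/k$, with $n_k$ independent of $j$. Let $\vartheta_{jk}:I_L\to[0,1]$ be an increasing homeomorphism which grows by the same amount on each of these intervals. Let $\vartheta_0:I_L\to[0,1]$ be affine, increasing and onto. Let $\xi_j:[0,1]\to I_L$ be the inverse of $\frac12\vartheta_0+\frac12\sum_k2^{-k}\vartheta_{jk}$.

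The $\xi_j$ are uniformly Lipschitz. If $|s-s'|<2^{-k-1}/n_k$, the interval between $\xi_j(s)$ and $\xi_j(s')$ contains no full interval of the $k$-th division, so $G_j$ has diameter at most $2/k$ on it. By the Arzel\`a--Ascoli theorem, along a subsequence $\xi_j\to\hat\xi$ and $G_j\circ\xi_j\to G$ uniformly. The function $\hat\xi$ is nondecreasing and onto. Where $G\neq\infty$ we have $G=(\hat\xi,\Gamma)$, with $\Gamma$ continuous.

Set $\Sing=\hat\xi(G^{-1}(\infty))$. This is a compact set containing $\Sigma$. For $\sigma\in I_L$ write $\hat\xi^{-1}(\sigma)=[s_-(\sigma),s_+(\sigma)]$. For all but countably many $\sigma$ this interval is a point $s$, and then $G_j(\sigma)\to G(s)$. Hence $\eta(V_j|U^-)\to\infty$ at all but countably many points of $\Sing$. By Fatou's lemma and \eqref{ap1}, $\Sing$ has measure zero.

For $\sigma\in I_L\setminus\Sing$ put $V(\sigma)=\Gamma(s_+(\sigma))$, and put $V=U^\pm$ for $\pm\xi>L$. Near a point $\sigma\notin\Sing$, the $V_j$ stay in a compact set, and $V(\sigma\pm)=\Gamma(s_\pm(\sigma))$. Near a point of $\Sing\setminus\Sigma$, they leave every compact set. Together with \eqref{ap2}, this proves (1).

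\step{3} By \eqref{ap1}, \eqref{id} and Helly's theorem, we may assume that $M_j$ converges pointwise on $I_L$ to a function $M$ of bounded variation, and that $V_j\,d\xi$ converges weakly. By Fatou's lemma, $V$ and $\eta(V)$ are integrable on $I_L$. Define $\mu$ as the weak limit minus $V\,d\xi$, so that $M'=-V-\mu$.

Let $J$ be a compact interval disjoint from $\Sing$. On $J$ we have $V_j\to V$ boundedly almost everywhere, so $\mu$ is supported in $\Sing$. The $M_j$ are uniformly Lipschitz on $J$, so they converge uniformly there. Also $\int_J|P_j|^2\le C\e_j$ for large $j$, by \eqref{diss}. It follows that $P_j\to0$ and $M=F(V)-\xi V$ almost everywhere. The functions $g_Z$ of the fans are bounded on $I_L$ and converge almost everywhere to $q(V|Z)-\xi\eta(V|Z)$. Now (2) follows from \eqref{id}, \eqref{ap2} and Fatou's lemma.

\step{4} Let $\sigma\in I_L\setminus\Sing$ and $m=M(\sigma)$. Since $M$ is continuous at $\sigma$, the one-sided limits of $V$ at $\sigma$ are equilibria of \eqref{prof}. On $[s_-(\sigma),s_+(\sigma)]$ we have $P_j\circ\xi_j\to F(\Gamma)-\sigma\Gamma-m$ uniformly. Let $[s_1,s_2]$ be a subinterval on which this limit does not vanish, and set
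$$y_j(s)=\big(\xi_j(s)-\xi_j(s_1)\big)/\e_j .$$
By \eqref{diss}, $\D_j\ge c/\e_j$ on $\xi_j([s_1,s_2])$ for large $j$. So the $y_j$ are bounded, and along a subsequence they converge pointwise to a nondecreasing function $y$. The functions $(V_j,P_j)(\xi_j(s_1)+\e_j\,\cdot)$ converge uniformly on $[0,y(s_2)]$ to a solution of
\begin{equation}\label{frozen}
\dot W=R(\sigma,W)\pi,\qquad\dot\pi=N(\sigma,W)\pi,\qquad \pi=F(W)-\sigma W-m\neq0 .
\end{equation}
Thus $W$ solves \eqref{prof}, and $\Gamma(s)=W(y(s))$. The function $q(W)-\sigma\eta(W)-\nabla\eta(W)\cdot\pi$ depends only on $W$, and its derivative is $-D^2\eta\,R\pi\cdot\pi<0$. So $W$ is injective. Since $\Gamma$ is continuous, $y$ is continuous. This proves (3).

\step{5} Let $\sigma=\sigma_0$ be finite and outside $\Sing$. Then $\Gamma$ runs from $U^-$ to $\bar U$ on $[0,s_+(\sigma_0)]$. Let $\underline s$ be the first $s$ at which $\Gamma(s)$ is an equilibrium, and set $\underline U=\Gamma(\underline s)$. By Step 4, the rest of $\Gamma$ is a chain from $\underline U$ to $\bar U$. If $\underline s=0$, take $W$ constant. Otherwise, by Step 4 and uniqueness for \eqref{frozen}, $\Gamma(s)=W(y(s))$ on $[0,\underline s[$ for a single solution with $W(0)=U^-$. As $s\to\underline s$ we have $\pi(y(s))\to0$. Since $\pi$ is a nonzero solution of a linear equation with bounded coefficients, $y(s)\to+\infty$. Hence $W(y)\to\underline U$, which proves (4).
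\end{proof}

\subsection{Conclusion of the proof}
Under Hypothesis 3 we have
$$\D=\e\|V'\|_V^2=\|B^{-1}P\|_V\,\|V'\|_V .$$
By the first equality and \eqref{ap1}, $\int_{I_L}\|V'\|_V\le C/\sqrt\e$. By Hypothesis 4 and the Hopf--Rinow theorem, closed bounded sets for the metric $\|\cdot\|_U$ are compact. So Lemma~\ref{l:exist} applies and gives existence. Properties (1)--(4) follow from Proposition~\ref{p:lim}.

Let $\sigma\in I_L$ be tame, and take for $A$ in \eqref{tame} the bound on $M$. By the second equality, $\D\ge c\|V'\|_V$ wherever $\xi\in I_L$, $|\xi-\sigma|\le c$ and $V\notin K$. So, near $\sigma$, the length of $V_j$ outside $K$ is bounded in the metric $\|\cdot\|_U$. Since $\Sing$ has measure zero, there are points arbitrarily close to $\sigma$ at which the $V_j$ lie in a compact set. Hence the $V_j$ stay in a compact set near $\sigma$, that is, $\sigma\notin\Sing$.

If all speeds are tame, a finite covering gives one $K$ and one $c$ for the whole of $I_L$. The same argument, started from $\xi=L$, confines all solutions to one compact set. Under Hypothesis~1, Theorem~\ref{t:bv} then bounds their total variation. \qed

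\section{Proof of Theorem~\ref{t:mhd}}\label{s:mhd}
\subsection{The structure of the system}
The flux of \eqref{mhd} is $F=(-u,\Pi,-b_0b,-b_0w,\Pi u-b_0\,b\cdot w)$. The function $e$ is concave in $U$, so $\U$ is convex, and
$$de=dE-u\,du-w\cdot dw-b\cdot d\beta+\tfrac12|b|^2d\tau .$$
Hypothesis 2 holds with $q=0$ and $\eta=-\log(e\tau^{\gamma-1})$, whose Hessian is
$$D^2\eta=\frac{de^2}{e^2}+(\gamma-1)\frac{d\tau^2}{\tau^2}+\frac{du^2+|dw|^2+\tau|db|^2}e .$$
The eigenvalues of $DF$ are the roots of
$$\xi\,(\tau\xi^2-b_0^2)\big[(\xi^2-\gamma p/\tau)(\tau\xi^2-b_0^2)-|b|^2\xi^2\big].$$
If $b\ne0$, the bracket is positive at $\xi=0$ and negative where $\tau\xi^2=b_0^2$, so all roots are simple. A multiple root therefore requires $b=0$ and $\tau\xi^2=b_0^2$. In that case the first three equations in $F(U)-\xi U=m$ determine $u$, $p$ and $w$. So Hypothesis $1'$ holds.

Let $\Sigma=\{0\}$ and $\PP=\{\pi_\tau=0\}$. For $\pi\in\PP$, let $R\pi$ be the vector whose components in the coordinates $(\tau,u,w,b,e)$ are
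$$\tau\Big(-\frac{\pi_u}{\xi\nu_1},\ \frac{\pi_u}{\nu_1},\ \frac{\pi_w}{\nu_2},\ \frac{\pi_\beta}{\nu_3},\ \frac{de(\pi)}{\nu_4}\Big).$$
Then $BR\pi=\pi$, the first component of $(DF-\xi)R\pi$ vanishes, and
$$D^2\eta\,R\pi\cdot\pi=\frac\tau e\Big(\frac{\pi_u^2}{\nu_1}+\frac{|\pi_w|^2}{\nu_2}+\frac{|\pi_\beta|^2}{\nu_3}+\frac{de(\pi)^2}{\nu_4e}\Big).$$
So (A) holds. The singular speed $0$ is cut out by the parameter $\delta$, a device used for the $p$-system in~\cite{JL3}.

Let $X$ be defined by requiring that $u,w,b,e$ and $F(V)-P$ take the same values at $-\delta$ and at $\delta$. It is a closed submanifold. It is parameterized by $\tau(\pm\delta)$, $(u,w,b,e)$ and $P(\delta)$, that is, by $14=2n$ numbers. For $x\in X$ the function $M$ is continuous at $0$. Moreover,
\begin{equation}\label{gmhd}
g=-\xi\eta+de(P)/e .
\end{equation}
Neither the form $de$ nor the number $de(F)=b_0\,b\cdot w-\frac12u|b|^2$ depends on $\tau$. So $g$ is continuous at $0$ as well.

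\subsection{Bounds away from the zero speed}
\begin{lemma}\label{l:mhd}
Let the data range in a compact set and let $h>0$. On $\{|\xi|\ge h\}$, all fans take values $V$ in one compact subset of $\U$, which does not depend on $\e$ or $\delta$.
\end{lemma}
\begin{proof}
We consider $h\le\xi\le L$. For negative $\xi$ the argument is the same, with derivatives taken with respect to $|\xi|$ and with outer endpoint $-L$ or $\sigma_0$. Constants may depend on $h$.

Since $P_\tau=0$, we have $u=-\xi\tau-M_\tau$. By \eqref{ap1},
\begin{equation}\label{PuPw}
P_u=(\gamma-1)\frac e\tau+\frac{|b|^2}2+\xi^2\tau+O(1),\qquad P_w=-b_0b-\xi w+O(1).
\end{equation}
For $\xi>\delta$, $\tau'$ has the sign of $-P_u$, and by \eqref{gmhd} $e'$ has the sign of $g+\xi\eta$. For $0<\xi<\delta$ both derivatives vanish. So there is $A=A(h)$ such that, on $[h/2,L]$,
\begin{gather*}
\tau'\le0\ \text{ where }\tau\ge A\text{ or }e/\tau\ge A,\\
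e'\ge0\ \text{ where }e\tau^{\gamma-1}\le1/A,\qquad e'\le0\ \text{ where }e\tau^{\gamma-1}\ge A .
\end{gather*}
By \eqref{ap1}, the integrals of $\tau$, $e$ and $|\eta|$ over $I_L$ are bounded. We prove four bounds at a point $\xi_0\in[h,L]$. Each holds for every $h$, so it may be used on $[h/2,L]$ in the following ones.
\begin{enumerate}
\item If $\tau(\xi_0)>A$, then $\tau\ge\tau(\xi_0)$ on $[h/2,\xi_0]$. Integrating $\tau$ gives $\tau(\xi_0)\le C$.
\item If $e(\xi_0)$ is small, then $e\le e(\xi_0)$ on $[h/2,\xi_0]$, so $\eta\ge-\log e(\xi_0)-C$ there. Integrating $\eta$ gives $e(\xi_0)\ge c$.
\item If $\tau(\xi_0)$ is small, then $e/\tau\ge A$, and $\tau$ does not increase on $[\xi_0,L]$. Hence $\tau(\xi_0)\ge\tau(L)\ge c$.
\item If $e(\xi_0)$ is large, then $e\ge e(\xi_0)$ on $[h/2,\xi_0]$. Integrating $e$ gives $e(\xi_0)\le C$.
\end{enumerate}
Thus $(\tau,e)$ stays in a compact subset of $]0,+\infty[^2$, and $u$ is bounded. The formula for $R$ now gives $\D\ge c(|P_u|+|P_w|)\,|(w,b)'|$. By \eqref{PuPw}, $|P_u|+|P_w|\ge1$ when $(w,b)$ is outside a fixed ball. So the length of $(w,b)$ outside this ball is bounded. Since $(w,b)$ is bounded at $\xi=L$, it is bounded on $[h,L]$.
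\end{proof}

\subsection{Conclusion of the proof}
Lemma~\ref{l:mhd} with $h=\delta$ shows that Lemma~\ref{l:exist} applies. So there are fans with the given data and with $\e_j,\delta_j\to0$. We apply Proposition~\ref{p:lim}. By Lemma~\ref{l:mhd}, $\Sing=\{0\}$. It remains to study the limit at $\xi=0$.

Since $F(V)=M+\xi V$ and $V$ is integrable,
$$\frac1h\int_0^h|F(V)-M(0+)|\le\frac1h\int_0^h|M-M(0+)|+\int_0^h|V|\longrightarrow0\qquad\text{as }h\to0^+,$$
and similarly on the left. Hence $u,\Pi,b,w$ have one-sided traces. So does $p=\Pi-\frac12|b|^2$, because $0\le p\le\Pi$. The vectors $M(0\pm)$ are given by the formula for $F$ evaluated at these traces. From $M'=-V-\mu$ we get $\mu=\bar\mu\,\boldsymbol\delta_0$, where
$$\bar\mu_\tau=[u],\quad\bar\mu_u=-[\Pi],\quad\bar\mu_w=b_0[b],\quad\bar\mu_\beta=b_0[w],\quad\bar\mu_E=-[\Pi u-b_0\,b\cdot w].$$
The bound on $\int_{I_L}E$ shows that $u_j$ and $w_j$ are bounded in $L^2(I_L)$. So $\bar\mu_u=0$ and $\bar\mu_w=0$. Therefore $[b]=0$, $[p]=0$ and $\bar\mu_E=-\Pi\bar\mu_\tau+b\cdot\bar\mu_\beta$.

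On $\U$ we have $\tau\ge0$, and $E\ge|\beta|^2/(2\tau)\ge z\cdot\beta-\frac12|z|^2\tau$ for every $z\in\R^2$. These inequalities are linear in $U$, so they pass to the weak limit and to its atom at $0$. Thus $\bar\mu_\tau\ge0$ and
$$-p\,\bar\mu_\tau\ge(z-b)\cdot(\bar\mu_\beta-b\,\bar\mu_\tau)-\tfrac12|z-b|^2\bar\mu_\tau\qquad\text{for all }z\in\R^2 .$$
Taking $z=b$ gives $p\,\bar\mu_\tau=0$. Taking $z$ close to $b$ then gives $\bar\mu_\beta=b\,\bar\mu_\tau$, and hence $\bar\mu_E=\frac12|b|^2\bar\mu_\tau$. These are the stated relations.

For gas dynamics one omits $w,b,\beta$ throughout this section. The eigenvalues $0$ and $\pm\sqrt{\gamma p/\tau}$ are then simple. So Proposition~\ref{p:bv} and Lemma~\ref{l:mhd} bound the variation on $\{|\xi|\ge h\}$ for every $h>0$. \qed

\end{document}
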